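\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The singular set]{Minimal hypersurfaces and the singular set for a class of Hessian quotient equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine where viscosity solutions of the $(n-1)$ Monge-Amp\`ere equation, and of the associated Hessian quotient equations, fail to be smooth. In every dimension, the singular set is the closure of the union of the smooth minimal hypersurfaces on which the solution is harmonic, and a dense open part of it is a minimal lamination. No convexity of the solution and no regularity of its singular set is assumed. As an application, we obtain the sharp Sobolev and H\"older conditions for interior regularity.
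\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a domain in $\R^n$, $n\geq3$. This paper is concerned with the interior regularity of solutions to
\begin{equation}\label{Eq}
\left(\frac{\sigma_n}{\sigma_l}\right)^{\frac{1}{n-l}}(\lambda[U])=\psi(x)\quad\mbox{in }\Omega,
\end{equation}
where $U=(\Delta u)I-\nabla^2u$, $\lambda[U]$ is the vector of eigenvalues of $U$, $\sigma_k$ is the $k$-th elementary symmetric function, $0\leq l\leq n-2$, and $\psi$ is smooth and positive. We put $m=n-l$ throughout. For $l=0$, \eqref{Eq} is the $(n-1)$ Monge-Amp\`ere equation $\det U=\psi^n$.

The condition $U\geq0$ defines the $(n-1)$-plurisubharmonic functions of Harvey-Lawson \cite{HL}. The complex form of the equation was studied by Fu-Wang-Wu \cite{FWW} and Tosatti-Weinkove \cite{TW}, and it underlies the proof of the Gauduchon conjecture by Sz\'ekelyhidi-Tosatti-Weinkove \cite{STW}. In the real case, Chu-Jiao \cite{CJ} obtained curvature estimates, and Chen-Tu-Xiang \cite{CTX} treated the Dirichlet problem for the quotients $\frac{\sigma_k}{\sigma_l}(\lambda[U])$, $l+2\leq k\leq n$, on Riemannian manifolds. For $k<n$, Chen-Dong-Han \cite{CDH} proved a purely interior $C^2$ estimate. For $k=n$, the known interior estimates are of Pogorelov type, see \cite{CJ,Di,Do,CTX2}. In fact singularities do occur when $m\geq3$: Pogorelov's example adapts to give the solution
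\begin{equation}\label{Pog}
u=(1+|x'|^2)|x_n|^{2-\frac2m},\qquad x=(x',x_n),
\end{equation}
near the origin, with a positive analytic $\psi$. So the local question left for this family is to describe the singularities when $k=n$.

\begin{definition}\label{def}
A continuous function $v$ is \emph{admissible} if $(\Delta v)I-\nabla^2v\geq0$ in the sense of distributions. The \emph{singular set} $\Sigma$ of a viscosity solution $u$ of \eqref{Eq} is the set of points near which $u$ is not $C^\infty$. We say that $\Sigma$ is \emph{laminated} at $y\in\Sigma$ if, after a similarity taking $y$ to the origin, a neighborhood of $y$ in $\Sigma$ is covered by pairwise disjoint minimal graphs over the unit disc of $\R^{n-1}$, with slope at most one, on each of which $u$ is harmonic. The relatively open set of such points is denoted by $\Sigma_0$.
\end{definition}

Minimal hypersurfaces are always smooth and embedded, but need not be complete. Harmonicity refers to the induced metric. Our main result is the following.

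\begin{theorem}\label{main}
Let $n\geq3$, $0\leq l\leq n-2$, and let $u\in C(\Omega)$ be a viscosity solution of \eqref{Eq}. Then $\Sigma$ is the closure in $\Omega$ of the union of all minimal hypersurfaces on which $u$ is harmonic, and $\Sigma_0$ is dense in $\Sigma$. In particular, $u$ is smooth if and only if there is no minimal hypersurface on which it is harmonic.
\end{theorem}

Thus a singular set of zero $(n-1)$-dimensional measure is empty. Theorem \ref{main} also reduces questions of regularity to a computation along a smooth hypersurface, and this gives sharp results.

\begin{theorem}\label{main-1}
Let $u$ be as in Theorem \ref{main}.

(1) If $m=2$, then $u$ is smooth.

(2) If $m\geq3$, and $u\in W^{2,m/2}_{loc}$ or $u\in C^{1,\alpha}_{loc}$ with $\alpha>1-\frac2m$, then $u$ is smooth.

(3) The Hausdorff measure $\mathcal H^{n-2/m}(\Sigma_0)$ is zero.
\end{theorem}

By \eqref{Pog}, neither exponent in (2) can be improved. The next theorem shows that every minimal hypersurface occurs, and that (3) is sharp.

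\begin{theorem}\label{main-2}
Let $m\geq3$ and $\psi\equiv1$.

(1) Every point of a minimal hypersurface $M$ is the center of a ball $B$ on which \eqref{Eq} has a viscosity solution with $M\cap B\subset\Sigma$.

(2) For every $\ve>0$ there is a viscosity solution in a ball for which $\Sigma_0$ has Hausdorff dimension greater than $n-\frac2m-\ve$.
\end{theorem}

We do not estimate the size of the closed nowhere dense subset $\Sigma\setminus\Sigma_0$ of $\Sigma$, and we do not know whether it can be nonempty.

For the Monge-Amp\`ere equation $\det\nabla^2u=\psi$, the work of Pogorelov and Caffarelli \cite{Ca} shows that the singular set is the union of the segments on which $u$ is affine. Theorem \ref{main} is the counterpart of this fact for \eqref{Eq}. Theorem \ref{main-1} corresponds to results of Urbas \cite{Ur}, Collins-Mooney \cite{CM} and Mooney \cite{Mo}. In that theory the segments come at once from convexity. Solutions of \eqref{Eq} need not have supporting planes, and the difficulty is to produce any smooth hypersurface inside a set which is at first only known to be closed. Harmonic functions on minimal hypersurfaces appeared earlier in Mooney \cite{Mo2}, who proved that a solution of $\sigma_2(\nabla^2u)=1$ cannot touch one from below. The case $m=2$ of Lemma \ref{mass} below is analogous to his result.

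In the proof we compare $u$ with its largest admissible majorant $h$ with the same boundary values, which agrees with $u$ on $\Sigma$. A maximum principle on $\Sigma$ gives a dense set of points near which $h$ is almost a convex function of one variable. We then improve this flatness in thinner and thinner cylinders. The rescaled functions have no uniform upper bound, but we show that their partial Legendre transforms converge to harmonic functions. The outcome is a H\"older continuous normal field on $\Sigma$, and Hopf's lemma then prevents the sheets of $\Sigma$ from meeting. We borrow several ideas: the Pogorelov estimate of Chou-Wang \cite{CW}, the measure estimate of Savin \cite{Sa}, the outward minimizing property of mean convex sets used by White \cite{Wh}, and the minimum principle of Kiselman \cite{Ki}.

Section 2 contains preliminaries, and Section 3 the $C^1$ and Pogorelov estimates. The harmonic approximation is proved in Section 4 and iterated in Section 5. In Section 6 we construct the leaves and prove Theorems \ref{main}, \ref{main-1} and \ref{main-2}.

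\section{Preliminaries}

Balls in $\R^n$ and $\R^{n-1}$ are denoted by $B_r$ and $D_r$. Let $A$ be a symmetric matrix with eigenvalues $\lambda_1\leq\dots\leq\lambda_n$, and let $\mu_i=\tr A-\lambda_i$. Then
$$\mu(A):=\mu_n=\min_P\tr_PA,$$
where $P$ ranges over the hyperplanes. We write $\Delta_Pv=\tr_P\nabla^2v$, and $\nabla',\Delta'$ for the operators in $x'$. The function $F=(\sigma_n/\sigma_l)^{1/m}$ is increasing, concave and homogeneous of degree one in the positive cone, and vanishes on its boundary, see \cite{CNS,Tr}. For $\mu(A)\geq0$ we put $Q(A)=F(\mu_1,\dots,\mu_n)$, so that \eqref{Eq} reads $Q(\nabla^2u)=\psi$.

\begin{proposition}\label{alg}
Let $\mu(A)>0$, $\mathcal F=\sum F_i$ and $a_i=1-F_i/\mathcal F$. With positive constants depending only on $n$, we have

(1) $|A|\leq C\tr A$ and $c\,\mu_{l+1}\cdots\mu_n\leq Q(A)^m\leq C\mu(A)(\tr A)^{m-1}$;

(2) $\partial Q/\partial\lambda_i=\mathcal Fa_i$, $\mathcal F\geq c$, $1\geq a_1\geq\dots\geq a_n>0$ and $a_{n-1}\geq\frac12$;

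(3) if $|\lambda_i|\leq\lambda_n/(10n)$ for all $i<n$, then $a_n\leq CQ/\lambda_n$ and $\mathcal F\geq c\lambda_n^{1-1/m}-Q$.
\end{proposition}

\begin{proof}
For (1), note that $\sum\mu_i=(n-1)\tr A$ and that $\sigma_l$ is comparable to $\mu_1\cdots\mu_l$. Concavity gives $F_1\leq\dots\leq F_n$ and
$$\mathcal F\geq F(\mu_1+1,\dots,\mu_n+1)-Q\geq F(1,\dots,1),$$
which proves (2). In (3) we have $\mu_i\geq\lambda_n/2$ for $i<n$, and we use the last display, (1) and $F_i\mu_i\leq Q$.
\end{proof}

We fix a radial mollifier which is positive exactly on $B_1$, and write $v_r$ for the mollification of $v$ at scale $r$. A function $v$ is admissible exactly when $\Delta_Pv\geq0$ for every $P$. In that case $v$ is subharmonic, $\nabla^2v$ is a measure, and $v_r$ is admissible. On a minimal hypersurface $M$ we have $\Delta_Mv_r=\tr_{TM}\nabla^2v_r$. Hence admissible functions are subharmonic on minimal hypersurfaces.

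A continuous function $u$ is a viscosity solution of \eqref{Eq} if two conditions hold at contact points with smooth functions $\varphi$. If $\varphi$ touches from above, then $\mu(\nabla^2\varphi)\geq0$ and $Q(\nabla^2\varphi)\geq\psi$. If $\varphi$ touches from below and $\mu(\nabla^2\varphi)>0$, then $Q(\nabla^2\varphi)\leq\psi$. On a ball, the Dirichlet problem with smooth data has a smooth admissible solution \cite{CNS,Tr,Gu}. By approximating the boundary values and using the comparison principle, $u$ is a uniform limit of smooth admissible solutions $u^j$ on any ball $B\Subset\Omega$. In particular $u$ is admissible. By concavity and Proposition \ref{alg}, we have locally
\begin{equation}\label{moll}
\Delta_Pu_r\,(\Delta u_r)^{m-1}\geq c>0\quad\mbox{for every }P.
\end{equation}

We denote the minimal surface operator by
$$\mathcal Mf=\Delta f-\frac{f_\alpha f_\beta f_{\alpha\beta}}{1+|\nabla f|^2}.$$
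We use the solvability of its Dirichlet problem on discs and its interior estimates, see \cite{GT}. In particular, if $\mathcal Mf=0$ and $|f|\leq\theta R$ in $D_R$, with $\theta\leq1$, then
\begin{equation}\label{mse}
|\nabla f|+R|\nabla^2f|+R^2|\nabla^3f|\leq C_\rho\theta\quad\mbox{in }D_{\rho R},\quad\rho<1.
\end{equation}

The next lemma is a form of the measure estimate in \cite{Sa}.

\begin{lemma}\label{ABP}
Let $D$ be a disc of radius at most one, $g$ a bounded lower semicontinuous function on $\overline D$, $K\geq1$ and $0\leq\ve\leq1$. Assume that $\Delta\varphi\leq\ve$ whenever a quadratic $\varphi$ touches $g$ from below at a point of $D$ where $|\nabla\varphi|,|\nabla^2\varphi|\leq nK$. Let $V\subset D$ be compact, and assume that for each $x\in V$ the minimum points of $g+\frac K2|\cdot-x|^2$ lie in $D$. Then the set of all these minimum points has measure at least $(1+\ve)^{-n}|V|$.
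\end{lemma}

\begin{proof}
The function $\Psi(x)=\max_y(x\cdot y-\frac12|y|^2-g(y)/K)$ is convex. Suppose it is twice differentiable at $x\in V$, with Hessian eigenvalues $\kappa_i\geq0$. Then $y=\nabla\Psi(x)$ is the minimum point belonging to $x$. By Legendre duality, for every $t>0$ the function $g$ is touched from below at $y$ by a quadratic with gradient $K(x-y)$ and eigenvalues $K\min\{(\kappa_i+t)^{-1}-1,n\}$. Their sum is at most $\ve$, so none of them equals $Kn$. Thus $\sum\kappa_i^{-1}\leq n-1+\ve$, and $\det\nabla^2\Psi(x)\geq(1+\ve)^{-n}$. The area formula for $\nabla\Psi$ finishes the proof.
\end{proof}

We write $\liminf_*$ and $\limsup^*$ for the half-relaxed limits. Let $g_j$ be lower semicontinuous functions on a disc $D$, uniformly bounded below. We call the sequence \emph{almost superharmonic} if the following holds for every $K$, every $D'\Subset D$ and all large $j$: a quadratic $\varphi$ which touches $g_j$ from below at a point of $D'$ where $|\nabla\varphi|,|\nabla^2\varphi|\leq K$ satisfies $\Delta\varphi\leq1/K$.

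\begin{lemma}\label{ae}
An almost superharmonic sequence has a subsequence for which $g=\liminf_*g_j$ is superharmonic or identically $+\infty$, and $g_j\to g$ almost everywhere. The same $g$ serves for all further subsequences.
\end{lemma}

\begin{proof}
Take a subsequence whose epigraphs converge. Then each $y$ is the limit of points $y_j$ with $g_j(y_j)\to g(y)$. The limit $g$ is a viscosity supersolution of the Laplace equation. It remains to prove convergence in measure, and by truncation we may assume that the $g_j$ are uniformly bounded.

Let $V\subset D$ be compact, and apply Lemma \ref{ABP} on a slightly smaller disc with $K$ large. We get sets $A_j$ with $|A_j|\geq|V|-o(1)$, such that $g_j(y)\leq g_j(y_j)+2K|y-y_j|$ for $y\in A_j$. Hence $(g_j-g)1_{A_j}\to0$ pointwise. Since $|D\setminus V|$ is arbitrarily small, the lemma follows.
\end{proof}

\section{$C^1$ estimates and Pogorelov estimates}

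The two estimates in this section are variants of known ones, see \cite{CW,Di,Do,CTX2}, and \cite{CF} for the equation $\mu(\nabla^2h)=0$. We prove them in the form needed later. For a smooth admissible solution $v$, let $L=\mathcal F^{-1}Q^{ij}\partial_{ij}$. Then $L=\sum a_i\partial_{ii}$ at a point where $\nabla^2v$ is diagonal, $Lv=\psi/\mathcal F$ and $Lv_k=\psi_k/\mathcal F$.

\begin{lemma}\label{C1}
If $v$ is a smooth admissible solution of \eqref{Eq} on $\overline B_r$, then
$$|\nabla v(0)|\leq C(n)\Big(\frac{\sup v-v(0)}r+r^2\sup|\nabla\psi|\Big).$$
\end{lemma}

\begin{proof}
We may take $r=1$. Let $z=\sup v-v+\sup|\nabla\psi|+\ve$, $\eta=1-|x|^2$, $\gamma=|\nabla v|/z$ and $\xi=\nabla v/|\nabla v|$. At a maximum point of $\log(\gamma\eta)$, where we may assume $\gamma\eta\geq4$, we have
$$\lambda_i\xi_i/|\nabla v|=-\gamma\xi_i-\eta_i/\eta.$$
Hence $\lambda_1\leq-(\gamma-2/\eta)|\nabla v|$. Admissibility gives $\lambda_{n-1}\geq|\lambda_1|/n$, so $\sum a_i\lambda_i^2\geq(a_1+c)\lambda_1^2$. Therefore
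\begin{align*}
0&\geq\frac{\sum a_i\lambda_i^2}{|\nabla v|^2}-2\sum a_i\Big(\gamma\xi_i+\frac{\eta_i}\eta\Big)^2+\gamma^2\sum a_i\xi_i^2-\frac C{\eta^2}-\frac C\gamma\\
&\geq c\gamma^2-\frac{C\gamma}\eta-\frac C{\eta^2}.
\end{align*}
Thus $\gamma\eta\leq C$, and we let $\ve\to0$.
\end{proof}

From now on $u$ is a viscosity solution of \eqref{Eq}. It is locally Lipschitz by Lemma \ref{C1}.

\begin{lemma}\label{C2}
Let $B\Subset\Omega$ be a ball and $G\Subset B$ an open set. If $w$ is admissible near $\overline G$ and $w\leq u$ on $\partial G$, then $w\leq u$ on $\Sigma\cap G$.
\end{lemma}

\begin{proof}
Let $w(y)>u(y)$ with $y\in G$. After mollifying $w$ and adding a small quadratic, we may assume that $w$ is smooth, $\mu(\nabla^2w)\geq c_0>0$ and $w<u$ on $\partial G$. Let $v=u^j$ and $\eta=w-v$. We bound $\eta^4\lambda_n(\nabla^2v)$ on $\{\eta>0\}$ independently of large $j$. The Evans-Krylov theorem then gives $y\notin\Sigma$.

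Consider $\log v_{\xi\xi}+4\log\eta+\frac b2|\nabla v|^2$ for unit vectors $\xi$, where $b>0$ and $4b|\nabla v|^2\leq1$. At its maximum we may assume that $\nabla^2v$ is diagonal, $\xi=e_n$ and $\eta\lambda_n$ is large. Then
\begin{equation}\label{first}
\frac{v_{nni}}{\lambda_n}+\frac{4\eta_i}\eta+bv_i\lambda_i=0.
\end{equation}
Differentiating the equation twice and using concavity, we get
\begin{align*}
0\geq{}&2\sum_{\lambda_i<\lambda_n}\frac{(a_i-a_n)v_{nni}^2}{\lambda_n(\lambda_n-\lambda_i)}+\sum_i a_i\Big(b\lambda_i^2-\frac{v_{nni}^2}{\lambda_n^2}-\frac{4\eta_i^2}{\eta^2}\Big)\\
&+\frac4\eta\Big(c_0-\frac C{\mathcal F}\Big).
\end{align*}
By \eqref{first}, the $i$-th term of the second sum is at least $a_i(\frac b2\lambda_i^2-C\eta^{-2})$.

Case 1: $|\lambda_i|\geq\lambda_n/(10n)$ for some $i<n$. Since $a_i\geq\frac12$, we obtain $\eta\lambda_n\leq C$.

Case 2: $|\lambda_i|\leq\lambda_n/(10n)$ for all $i<n$. By Proposition \ref{alg}(3), the first sum is at least $\frac32\sum_{i<n}a_iv_{nni}^2/\lambda_n^2$ and the last term is positive. By \eqref{first},
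$$\frac{4\eta_i^2}{\eta^2}\leq\frac{v_{nni}^2}{2\lambda_n^2}+\frac b8\lambda_i^2.$$
So the terms with $i<n$ have a nonnegative sum. The term with $i=n$ is nonnegative because $\eta\lambda_n$ is large. This is a contradiction.
\end{proof}

\begin{lemma}\label{sing}
(1) If $\varphi$ is smooth and $(u-\varphi)|_\Sigma$ has a local minimum at $y$, then $\mu(\nabla^2\varphi(y))\leq0$.

(2) On each ball $B\Subset\Omega$ there is a locally Lipschitz admissible function $h\geq u$ such that $h=u$ on $\Sigma\cap B$ and $\mu(\nabla^2h)\leq0$ in the viscosity sense. If $\ell$ is affine and $h<\ell$ on $B_d(x)\subset B$, then $|\nabla\log(\ell-h)|\leq C(n)/d$ on $B_{d/2}(x)$.
\end{lemma}

\begin{proof}
(1) Suppose not. After adding a small quadratic, $\varphi$ is admissible near a small closed ball $\overline G$ centered at $y$, $\varphi(y)>u(y)$, and $\varphi<u$ on $\Sigma\cap\partial G$. Choose $\zeta\in C_c^\infty(\Omega\setminus\Sigma)$ with $\varphi-\zeta\leq u$ on $\partial G$. On the support of $\zeta$ we have $\mu(\nabla^2u)\geq c>0$. Hence $w=(1-\ve)u+\ve(\varphi-\zeta)$ is admissible for small $\ve$, and it contradicts Lemma \ref{C2}.

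(2) Let $h^j$ solve $Q(\nabla^2h^j)=1/j$ in $B$, with $h^j=u^j$ on $\partial B$. For $i>j$, comparison gives $|h^i-h^j|\leq C/j+\sup|u^i-u^j|$. So $h^j$ converges uniformly to an admissible $h\geq u$, with $h=u$ on $\partial B$ and $\mu(\nabla^2h)\leq0$. Lemma \ref{C2} for $w=h-\ve$ gives $h=u$ on $\Sigma\cap B$. The last assertion follows from Lemma \ref{C1} for $h^j-\ell$.
\end{proof}

\section{Estimates in thin cylinders}

We first show that the sublevel sets of an admissible function in a thin region meet most vertical lines in intervals.

\begin{lemma}\label{cross}
Let $f^-<f^+$ solve $\mathcal Mf^\pm=0$ near a closed disc $\overline D$ of radius $\rho$, with $|\nabla f^\pm|\leq\theta\leq1$ and $f^+-f^-\leq\theta\rho$. Let $\Phi$ be admissible near $G=\{x'\in\overline D,\ f^-\leq x_n\leq f^+\}$, and negative on the graph of a continuous function $f$ with $f^-<f<f^+$.

(1) Call $x'$ \emph{exceptional} if $\Phi(x',\cdot)$ takes a positive value between two negative values. The exceptional set has measure at most $C(n)\theta\rho^{n-1}$.

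(2) Let the \emph{upper exit height} $g(x')$ be the least $x_n>f(x')$ for which $\Phi(x',x_n)\geq0$ or $x_n=f^+(x')$. Then $g$ is lower semicontinuous and $\mathcal Mg\leq0$ in the viscosity sense. The symmetric statement holds for the lower exit height.
\end{lemma}

\begin{proof}
(1) By mollification and Fatou's lemma we may assume that $\Phi$ is smooth. The field $Z=\nabla\Phi/(|\nabla\Phi|^2+t)^{1/2}$, $t>0$, has nonnegative divergence because $\Phi$ is admissible. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\ve,\infty)$. Integrating $\operatorname{div}(\chi(\Phi)Z)$ and letting $t\to0$, we find
$$\int_G|\nabla\chi(\Phi)|\leq\int_{\partial G}\chi(\Phi)\leq\int_D\sum_\pm\chi(\Phi(x',f^\pm))\,dx'+C\theta\rho^{n-1}.$$
On each vertical segment $\chi(\Phi)$ vanishes somewhere, so its variation is at least the sum of its two end values. The variation is larger by at least $2$ if $\chi(\Phi)$ takes the values $0,1,0$ in this order. Now let $\ve\to0$.

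(2) Lower semicontinuity is clear. Suppose that $\varphi$ touches $g$ from below and $\mathcal M\varphi>0$. On a small disc around the contact point, solve $\mathcal M\varphi_1=0$ with the boundary values of $\varphi$. Then $\varphi_1>\varphi$ inside, so $c=\max(\varphi_1-g)>0$ is attained inside. If the disc is small, then $\varphi_1-c>f$. On the boundary $\varphi_1-c<g\leq f^+$, and so $\varphi_1-c<f^+$ throughout. Hence on the minimal graph of $\varphi_1-c$, the subharmonic function $\Phi$ is negative on the boundary and nonnegative at an interior point. This is impossible.
\end{proof}

We call a polynomial \emph{horizontal} if it is the sum of an affine function of $x$ and a harmonic quadratic form in $x'$. On the cylinder $\mathcal C=\overline D_R\times[-H,H]$ we use the variables $X=x'/R$ and $Y=x_n/H$. Its \emph{faces} are the sets $Y=\pm1$. In the next proposition, $h,q,R,H,E$ all depend on an index $j\to\infty$.

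\begin{proposition}\label{harm}
Let $\theta=H/R\to0$. Let $h$ be admissible in $B_{2R}$, with $\mu(\nabla^2h)\leq0$ in the viscosity sense, and let $q$ be horizontal with $|\nabla^2q|=o(E/H^2)$. Put $v_j(X,Y)=(h-q)/E$. Assume that there are constants $a,C$ such that $v_j\geq-C$ in $\mathcal C$, $v_j\geq a+2$ on the faces, and $v_j\leq a$ on a minimal graph over $D_R$ contained in $\mathcal C$.

Then, along a subsequence, $w_j(X)=\min_{|Y|\leq1}v_j(X,Y)$ converges locally uniformly in $D_1$ to a harmonic function $w$. Moreover, there are minimal graphs over $D_{R/2}$, contained in $\mathcal C$, on which $v_j\leq w+o(1)$.
\end{proposition}

\begin{proof}
We take $a=0$ and pass to subsequences freely. If $P$ has unit normal $(\nu',\nu_n)$, then $|\Delta_Pq|\leq|\nabla^2q||\nu'|^2$ and $\Delta_Px_n^2=2|\nu'|^2$. So
$$V_j=(h-q+|\nabla^2q|x_n^2)/E$$
is admissible, and $V_j=v_j+o(1)$ in $\mathcal C$.

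\textbf{Step 1}: The lower limit is superharmonic.

Choose $\ve_j\to0$ so slowly that $\theta^2+|\nabla^2q|H^2/E=o(\ve_j)$. The minimum of $v_j-\ve_jY^2$ over $Y$ is attained away from the faces. If a quadratic $\varphi(X)$ with bounded Hessian touches this minimum from below, then $q+E\varphi+E\ve_jY^2$ touches $h$ from below. Its Hessian is block diagonal, and for large $j$ the vertical eigenvalue is the largest. Thus $\mu\leq0$ means $\Delta\varphi\leq0$. By Lemma \ref{ae}, $w=\liminf_*w_j$ is superharmonic, $-C\leq w\leq0$, and $w_j\to w$ almost everywhere.

\textbf{Step 2}: We choose a vertical scale.

Let $x_n=f(x')$ be the given minimal graph. Let $g_j^\pm(X)>0$ be the vertical distances from it to the first points above and below it at which $V_j=1$. Set
$$d=\min_{\overline D_{1/2}}(g_j^++g_j^-)\in(0,2H],\qquad z=\frac{x_n-f(x')}d.$$
By \eqref{mse}, for $\varphi$ with bounded first and second derivatives we have, locally uniformly in $X\in D_1$,
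\begin{equation}\label{lin}
\mathcal M\big(f+d\varphi(\cdot/R)\big)=dR^{-2}(\Delta\varphi+o(1)).
\end{equation}
So $g_j^\pm/d$ are almost superharmonic by Lemma \ref{cross}(2). Let $g^\pm\geq0$ be their limits from Lemma \ref{ae}. By the choice of $d$, both are finite at some point, and $g^++g^-\geq1$ almost everywhere in $D_{1/2}$. Hence they are superharmonic, and $g^++g^->0$ in $D_1$. The set
$$O=\{(X,z):|X|<1,\ -g^-(X)<z<g^+(X)\}$$
is open. For large $j$, any given compact subset of $O$ corresponds to a subset of $\mathcal C$ on which $-C\leq V_j\leq1$.

Consider the countably many choices of a rational closed disc $D'\subset D_1$, a rational $z_0$, an integer $K>|z_0|$, and a rational polynomial
$$\pi=b_0+b_1z-b_2(z^2+|X|^2),\qquad b_2>0,$$
such that $D'\times\{z_0\}\subset O$ and $\pi>1$ on this set. We claim that $V_j-\pi$ is admissible near $\{X\in D',|z|\leq K\}$ for large $j$. Let $\omega$ be the sine of the angle between a hyperplane $P$ and the level set of $z$. These level sets are minimal, so $|\Delta_Pz|\leq C\theta\omega/(dR)$ by \eqref{mse}. The claim follows from
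$$-\Delta_P\pi\geq2b_2\Big(\frac{\omega^2}{d^2}+\frac1{R^2}\Big)-\frac{C\theta\omega}{dR}\geq0.$$

We apply Lemma \ref{cross} to each $V_j-\pi$, starting from the graph $z=z_0$, and to $V_j-\frac12$ in $\mathcal C$. The exceptional sets have measure $o(1)$ in the variable $X$. By Lemma \ref{ae}, \eqref{lin} and a diagonal argument, we may assume that almost every $X$ is \emph{good} in the following sense. For each of these functions, $X$ is exceptional for only finitely many $j$. The exit heights of each $V_j-\pi$, measured in $z$, converge at $X$ to their half-relaxed limits (the lower limit for upper exit heights, and conversely). Finally, $w_j(X)\to w(X)$ and $g_j^\pm(X)/d\to g^\pm(X)<\infty$.

Having fixed this subsequence, we define on $O$
$$V(X,z)=\limsup\nolimits^*V_j,\qquad \overline w(X)=\inf_zV(X,z).$$
Both functions are upper semicontinuous, and $\overline w\geq w$. Moreover, $V$ is convex in $z$. Otherwise, for infinitely many $j$, a function $V_j-\chi(z)-K|X-X_0|^2$ would have an interior maximum, with $\chi''<0$ and $K$ fixed. But the Euclidean Laplacian of $\chi(z)+K|X-X_0|^2$ is $d^{-2}(\chi''+o(1))$, and $V_j$ is subharmonic.

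\textbf{Step 3}: We show that $\overline w(X)=w(X)$ at every good $X$.

Let $z_j$ be the height of a minimum point of $V_j$ on the segment of $\mathcal C$ over $X$. Since $X$ is not exceptional for $V_j-\frac12$, we have $-g_j^-\leq dz_j\leq g_j^+$. So $z_j$ has a limit point $z_*\in[-g^-(X),g^+(X)]$. Take a rational $z_0\neq z_*$ with $(X,z_0)\in O$, say $z_0<z_*$. Given a rational $\ve>0$, choose $K>|z_*|$, a disc $D'$ around $X$, and $\pi$ as in Step 2, such that
$$w(X)<\pi(X,z_*)<w(X)+\ve.$$
For infinitely many $j$, the function $(V_j-\pi)(X,\cdot)$ is negative at $z_0$ and $z_j$, hence nonpositive between them. The upper exit height of $V_j-\pi-\ve$ at $X$ is then at least $z_j$. Since $X$ is good, the lower half-relaxed limit of these exit heights is at least $z_*$ at $X$. It follows that $V(X,z)\leq\pi(X,z)+\ve$ for $z_0<z<z_*$. Letting $z\to z_*$ gives $\overline w(X)\leq w(X)+2\ve$.

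\textbf{Step 4}: We construct the minimal graphs.

For almost every $\rho\in(\frac12,1)$ we have $\overline w=w$ almost everywhere on $\partial D_\rho$. Fix such a $\rho$, and a harmonic polynomial $\varphi$ with $\varphi>\overline w$ on $\partial D_\rho$. The open set $\{V<\varphi\}\subset O$ has nonempty convex vertical sections over $\partial D_\rho$. By a partition of unity and approximation, it contains the graph over $\partial D_\rho$ of a harmonic polynomial $\xi$. Since $g^\pm$ are superharmonic, $-g^-<\xi<g^+$ on $\overline D_\rho$.

Let $M_j=\{z=\xi_j(X)\}$ be the minimal graph over $|X|\leq\rho$ with boundary values $\xi$. By \eqref{lin}, the functions $\xi\pm\ve(\rho^2-|X|^2)$ are barriers for large $j$. Hence $\xi_j\to\xi$ uniformly and $M_j\subset\mathcal C$. The barriers and the maximum principle for the gradient also show that $M_j$ has slope $O(\theta)$. Therefore $V_j-\varphi+C\theta^2|X|^2$ is subharmonic on $M_j$. Since $V_j<\varphi$ on $\partial M_j$ for large $j$, we get
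$$w_j\leq V_j\leq\varphi+o(1)\quad\mbox{on }M_j.$$
We can take $\varphi$ arbitrarily close, on compact subsets of $D_\rho$, to the Poisson integral of $\overline w$. This equals the Poisson integral of $w$, which is at most $w=\liminf_*w_j$. So $w$ equals its Poisson integral, and $w_j\to w$ locally uniformly in $D_\rho$. A diagonal choice of the graphs $M_j$ finishes the proof.
\end{proof}

\section{Flatness estimates on the singular set}

Fix $x_0\in\Sigma$, a ball $B\Subset\Omega$ centered at $x_0$, and a smaller concentric ball $B'$. Let $h$ be given by Lemma \ref{sing}. In this section, constants $C$ may depend on these data, but not on the small parameter $r$.

\begin{lemma}\label{point}
For every small $r$ there are a point $y_r\in\Sigma\cap B'$ and Euclidean coordinates centered at $y_r$ in which
\begin{equation}\label{flat}
\int_{B_{8r}}\Delta'(u+h)\leq Cr^{n+1},\qquad\int_{B_{8r}}|\nabla\nabla'h_r|^2\leq Cr^n.
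\end{equation}
\end{lemma}

\begin{proof}
Consider on $\Sigma\cap\overline{B'}$ the function
$$\frac{(u+h)_{40r}-2u}r+b\,(|\nabla h_r|^2)_{16r}-K|x-x_0|^2.$$
The first two terms are bounded independently of $r$, because $u,h$ are Lipschitz and agree on $\Sigma$. For large $K$, the maximum is attained at some $y_r\in B'$. By Lemma \ref{sing}(1), there is a hyperplane $P$ such that at $y_r$
$$\frac1r\Delta_P(u+h)_{40r}+2b\big(|\nabla\nabla_Ph_r|^2+\nabla h_r\cdot\nabla\Delta_Ph_r\big)_{16r}\leq2nK.$$
Since $\Delta_Ph\geq0$, we have $(|\nabla\Delta_Ph_r|)_{16r}\leq Cr^{-1}\Delta_Ph_{40r}$. We choose $b$ small and take $P=\{x_n=0\}$.
\end{proof}

We use these coordinates from now on, and call their last unit vector $e$.

\begin{lemma}\label{oneD}
For small $r$ there are a linear function $\ell(x')$ with $|\nabla\ell|\leq C$ and a convex function $g(x_n)$ such that
$$|h-\ell-g|\leq r^2|\log r|^{8n}\quad\mbox{in }B_{2r}.$$
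\end{lemma}

\begin{proof}
Let $\nabla\ell$ be the mean of $\nabla'h_r$ on $B_{8r}$, and put $k(x)=r^{-2}(h-\ell)(rx)$. On $B_8$, the measure $\Delta'k$ has mass at most $Cr$, and $\Delta k$ has mass at most $C/r$. The Cauchy-Schwarz inequality for $(\Delta k)I-\nabla^2k\geq0$ shows that $\partial_n\nabla'k$ has mass at most $C$. Hence for $\alpha<n$,
$$\Delta k_\alpha=\partial_\alpha(\Delta'k)+\partial_n(k_{\alpha n})$$
is the divergence of a measure of bounded mass. The difference between the Dirac mass and the mollifier is the Laplacian of a $W^{1,1}$ function supported in $\overline B_1$. So $k_\alpha$ differs from its mollification at scale one by at most $C$ in $L^1(B_6)$. By \eqref{flat} and the Poincar\'e inequality, $\|\nabla'k\|_{L^1(B_6)}\leq C$.

Let $g_0(x_n)$ be the average of $k(\cdot,x_n)$ against a fixed smooth probability density in $D_4$. Since $k_{nn}\geq-\Delta'k$, it is within $C$ of a convex function $g_1$ on $[-4,4]$. Put $\eta=g_1-k$. The Poincar\'e inequality in $x'$, applied to $k$ and $k_n$, gives
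\begin{equation}\label{L1}
\int_{D_4}\sup_{|x_n|\leq4}|\eta|\,dx'\leq C.
\end{equation}
As $\eta$ is superharmonic in $x'$, we get $\eta\geq-C$ in $B_3$. Also $\eta\leq C/r$ there. With $\rho=|\log r|^{-2}$, it remains to prove $\eta\leq\rho^{-4n}$ in $B_2$.

Suppose that this fails at some point. As long as it is possible, move a distance at most $2\rho$ so as to increase $\eta$ by a factor $1.01$. This stops after $C|\log r|$ moves, at a point of $B_{5/2}$ which we take as the origin. Then $A=\eta(0)\geq\rho^{-4n}$ and $\eta\leq1.01A$ in $B_{2\rho}$. Let $d\leq\rho^2$ be the largest number with $g_1(d)+g_1(-d)-2g_1(0)\leq2A$. Subtracting the same affine function of $x_n$ from $g_1$ and $k$, we may assume that $g_1(0)=0$ and $g_1(d)=g_1(-d)\leq A$. Then $|g_1|\leq A$ on $[-d,d]$.

Case 1: $d=\rho^2$. Here $k<2A$ in $B_d$ and $k(0)=-A$. By Lemma \ref{sing}(2), $\eta\geq A/2$ on $D_{cd}\times\{0\}$. This contradicts \eqref{L1}.

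Case 2: $g_1(\pm d)=A$. On $\overline D_\rho\times[-d,d]$ let
$$T=\frac{k-0.9g_1}A-\frac{x_n^2}{100d^2}=\frac{0.1g_1-\eta}A-\frac{x_n^2}{100d^2}.$$
Then $T(0)=-1$, $T\geq-1.12$, and $T\geq-0.92$ for $x_n=\pm d$. Set
$$T_*(X)=\min\{-0.95,\ \min_{|x_n|\leq d}T(\rho X,x_n)\}.$$
For small $r$, this function satisfies the hypothesis of Lemma \ref{ABP} on $D_1$, with $K=10$ and $\ve=0$. Indeed, we replace $g_1$ by a supporting line at the contact point, and use $d/\rho\to0$ as in Step 1 of Proposition \ref{harm}. Taking $V=\overline D_{1/20}$, we find that $T_*\leq-0.98$ on a set of measure at least $c(n)$. Over this set $\sup_{x_n}\eta\geq A/2$. Hence $A\rho^{n-1}\leq C$ by \eqref{L1}, again a contradiction.
\end{proof}

We now set up the iteration. Let $\kappa=1/(100n^2)$, $\beta=2-\kappa$ and $\ve_0=10^{-5}$. For a small $\delta=\delta(n)$ and $i\geq0$, put
$$R_i=\delta^ir,\qquad H_i=\delta^{5i/4}r^{1+\kappa/4},\qquad E_i=10^{-4}H_i^\beta,$$
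$$\theta_i=H_i/R_i,\qquad N_i=E_i/R_i^2,\qquad\Lambda_i=E_i/H_i^2.$$
The sequences $\theta_i$, $N_i$ and $1/\Lambda_i$ decay geometrically, and
\begin{equation}\label{par}
\theta_i\leq R_i^{\kappa/4},\quad H_i\geq R_i^2,\quad N_i\leq r^{-\kappa}\delta^{2i/5},\quad\Lambda_i\leq R_i^{-2\kappa}.
\end{equation}

Let $y\in\Sigma\cap B_{r/2}$. On $|s|\leq2H_0$, take the convex envelope of $h(y+se)-|s|^\beta$, and let $t$ be the slope of a line supporting it at $s=0$. Then $|t|\leq C$, and
$$G(s)=h(y+se)-ts-|s|^\beta$$
attains its minimum at points $s^-\leq0\leq s^+$. Replacing $e$ by $-e$ for this $y$ if necessary, we assume $|s^-|\leq s^+$. Conditions (d) and (e) below serve to show that $s^-=0$.

\begin{proposition}\label{iter}
There are $\delta$ and $C_0$, depending only on $n$, such that the following holds for small $r$. For each $y\in\Sigma\cap B_{r/2}$ and $i\geq0$, there are Euclidean coordinates centered at $y$ with last unit vector $\nu_i$, and a polynomial $q_i$ horizontal in them, such that, with $\mathcal C_i=\overline D_{R_i}\times[-H_i,H_i]$:

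(a) $h\geq q_i-E_i$ in $\mathcal C_i$, and $h\geq q_i+10E_i$ on its faces;

(b) $h\leq q_i+E_i$ on a minimal graph over $D_{R_i}$ contained in $\mathcal C_i$;

(c) $\partial_eq_i(y)=t$, $\nu_0=e$, $q_0$ is affine with $|\nabla q_0|\leq C$, and for $i\geq1$
\begin{gather*}
|\nu_i-\nu_{i-1}|\leq C_0\theta_{i-1},\qquad|\nabla^2q_i|\leq|\nabla^2q_{i-1}|+C_0N_{i-1},\\
|\nabla q_i(y)|\leq|\nabla q_{i-1}(y)|+C_0E_{i-1}/R_{i-1};
\end{gather*}

(d) $|s^-|\leq\ve_0H_i$;

(e) either $s^+\leq\ve_0H_i$, or $u\leq q_i$ on $\overline D_{R_i}\times\{\ve_0H_i/2\}$.
\end{proposition}

\begin{proof}
We argue by contradiction. Take $r_j\to0$ and points $y_j$ for which the construction cannot be started, or has reached a level $i=i_j$ and cannot be continued. We drop the index $i$ and pass to subsequences freely. In the variables $(X,Y)$ of $\mathcal C_i$, put
$$v_j=(h-q)/E,\qquad\widetilde v_j=(u-q)/E\leq v_j,\qquad a^\pm=\lim s^\pm/H,$$
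where $a^+=\infty$ is allowed. Since $y\in\Sigma$, we have $\widetilde v_j(0)=v_j(0)$. By (c), $|\nu_i-e|\to0$, $|\nabla q|\leq C$ in $\mathcal C_i$, and $|\nabla^2q|\leq CN_0=o(\Lambda)$.

\textbf{Step 1}: If $\widetilde v_j$ is locally bounded above, uniformly in $j$, on an open subset of $\{|X|<2,|Y|<2\}$, then $\widetilde v_j\to-\infty$ locally uniformly there.

Suppose that $\widetilde v_j\geq-C$ at points $x_j$ whose rescaled positions $(X_j,Y_j)$ converge in this open set.

Case 1: $\delta^i\leq r^{1/(4n)}$. For a large fixed $K$, the function $\widetilde v_j-K|X-X_j|^2-K|Y-Y_j|^2$ has an interior maximum. So $u$ is touched from above by a quadratic $\varphi$ with $\Delta'\varphi\leq CN$ and $\Delta\varphi\leq C\Lambda$. Proposition \ref{alg}(1) and \eqref{par} give
$$c\leq N\Lambda^{m-1}\leq r^{\frac1{12n}-\frac1{40n}}\to0.$$

Case 2: $\delta^i>r^{1/(4n)}$. The subharmonic function $u-q$ is at most $CE$ on a ball $B_{2cH}(x_j)$, and at least $-CE$ at its center. Hence $\Delta u_{cH}(x_j)\leq C\Lambda$. By \eqref{flat}, $\Delta_{e^\perp}u_{cH}(x_j)\leq Cr(r/H)^n$. Now \eqref{moll} and \eqref{par} give
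$$c\leq r(r/H)^n\Lambda^{m-1}\leq r^{1/2}\to0.$$
Both cases are impossible.

\textbf{Step 2}: The level $i=0$.

Translate the origin to $y$, and let $q_0=\ell(x')+tx_n+\min G$. Since $E_0\geq10^{-4}r^{2-\kappa/2}$, Lemma \ref{oneD} shows that for $|X|\leq\frac54$ and $|Y|\leq2$,
$$v_j=10^4|Y|^\beta+\frac{G(HY)-\min G}E+o(1).$$
It also shows that $v_j$ is within $o(1)$ of a convex function of $Y$. So $v_j$ is bounded above for $s^-\leq HY\leq s^+$. If $a^-<0$, then $a^+>0$, and Step 1 contradicts $\widetilde v_j(0)\geq0$. Hence $a^-=0$. Now (a), (c) and (d) are clear, (b) holds on the disc $x_n=s^-$, and (e) follows from Step 1. Thus we may assume that (a)--(e) hold at level $i$, and we construct level $i+1$.

\textbf{Step 3}: The limit objects.

For $|\tau|\leq1$, Proposition \ref{harm} applies to $v_j-\tau Y$. We need it for only finitely many $\tau$. It gives a harmonic function $w^\tau$ with $|w^\tau|\leq2$, and minimal graphs $M_j^\tau$, such that
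\begin{equation}\label{wt}
v_j-\tau Y\geq w^\tau-o(1)\quad\mbox{for }|X|\leq\tfrac12,\ |Y|\leq1,
\end{equation}
with equality up to $o(1)$ on $M_j^\tau$. By \eqref{mse}, $M_j^\tau$ converges locally uniformly to a harmonic graph $Y=\xi^\tau(X)$ over $D_{1/2}$, with $|\xi^\tau|\leq1$. Evaluating \eqref{wt} for $\tau'$ on $M_j^\tau$, we get
\begin{equation}\label{mono}
w^{\tau'}\leq w^\tau+(\tau-\tau')\xi^\tau.
\end{equation}
In particular $\xi^\tau$ is nondecreasing in $\tau$.

On the part of the line $y+se$ inside $\mathcal C_i$, we have $X=o(1)$, $Y=s/H+o(1)$ and $q=q(y)+ts+o(E)$. Compare the point where this line crosses $M_j^\tau$ with the point $y+s^\pm e$, where $G$ is least. By \eqref{wt},
\begin{equation}\label{line}
10^4|\xi^\tau(0)|^\beta-\tau\xi^\tau(0)\leq10^4|a^\pm|^\beta-\tau a^\pm\quad\mbox{if }|a^\pm|<1.
\end{equation}
If $|a^\pm|\leq\ve_0$, let $\tau^\pm$ be the derivative of $10^4|\cdot|^\beta$ at $a^\pm$. Then $|\tau^\pm|\leq1$, and \eqref{line} gives $\xi^{\tau^\pm}(0)=a^\pm$.

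If the first alternative in (e) holds, let $M_j^+=M_j^{\tau^+}$ and $\xi^+=\xi^{\tau^+}$. Otherwise let $M_j^+$ be the disc in (e), and $\xi^+\equiv\ve_0/2$. In both cases $\xi^+(0)\geq\min\{a^+,\ve_0/2\}$.

\textbf{Step 4}: We show that $a^-=0$.

On all the graphs just defined we have $\widetilde v_j\leq4$. We claim that $\widetilde v_j\leq5$ between any two of them over $|X|\leq\frac14$. By (b) and the Lipschitz bounds, $\widetilde v_j\leq1+CH/E\leq C/H$ in $\mathcal C_i$. Given a point $\bar x$ between the graphs, consider the harmonic function
$$\cos\frac{x_n}H\ \sum_{\alpha<n}\cosh\frac{x_\alpha-\bar x_\alpha}H.$$
It is positive in $\mathcal C_i$, at most $n$ at $\bar x$, and at least $c\exp(c/\theta)$ where $|x'-\bar x'|=R/8$. By \eqref{par}, $H\exp(c/\theta)\to\infty$. The claim follows from the maximum principle for $u-q$.

If $a^-<0$, then $\xi^{\tau^-}(0)<0<\xi^+(0)$. By the claim and Step 1, $\widetilde v_j(0)\to-\infty$, contrary to (a). So $a^-=0$, and (d) holds at level $i+1$.

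\textbf{Step 5}: The level $i+1$.

Let $\gamma=\delta^{5/4}$, so that $H_{i+1}=\gamma H$ and $E_{i+1}=\gamma^\beta E$. Let $\tau_0=30\gamma^{\beta-1}$, which is at most one for small $\delta$. Since $a^-=0$, \eqref{line} gives $\xi^0(0)=0$ and $|\xi^{\pm\tau_0}(0)|\leq0.003\gamma$. By the Harnack inequality, $0\leq\xi^{\tau_0}-\xi^{-\tau_0}\leq\gamma/10$ in $D_{2\delta}$. From \eqref{wt} and \eqref{mono} we obtain, for $|X|\leq2\delta$,
\begin{equation}\label{barr}
v_j\geq w^0+\tau_0\big(|Y-\xi^0|-\gamma/10\big)_+-o(1).
\end{equation}

Let $T$ be the second order Taylor polynomial of $w^0$ at $0$, and let $b=\nabla\xi^0(0)$. We fix $\delta(n)$ so small that in $D_{2\delta}$
\begin{equation}\label{tay}
|w^0-T|\leq C(n)\delta^3\leq\gamma^\beta/2,\qquad|\xi^0-b\cdot X|\leq C(n)\delta^2\leq\ve_0\gamma/10.
\end{equation}
Rotate the coordinates by an angle at most $C(n)\theta$, so that the hyperplane $Y=b\cdot X$ becomes $\hat x_n=0$. This defines $\nu_{i+1}$. In $\mathcal C_i$ we have
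$$\hat x'=x'+O(\theta H),\qquad\hat x_n/H=Y-b\cdot X+o(1).$$
To define $q_{i+1}$, replace $x'$ by $\hat x'$ in the quadratic part of $q$, add $ET(\hat x'/R)$, and add the multiple of $\hat x_n$ which restores $\partial_eq_{i+1}(y)=t$. The first change is $O(|\nabla^2q|H^2)=o(E)$. The last has slope $o(E/R)$, so it is also $o(E)$. Thus (c) holds, and $q_{i+1}=q+E(T(X)+o(1))$ in $\mathcal C_{i+1}$.

Now (a) follows from \eqref{barr} and \eqref{tay}, because $|Y-\xi^0|\geq0.9\gamma$ on the new faces and $0.8\gamma\tau_0=24\gamma^\beta$. Condition (b) holds on $M_j^0$. For (e), suppose that $s^+>\ve_0\gamma H$, so that $a^+\geq\ve_0\gamma$. For small $\delta(n)$ we have $\xi^+-\xi^0\geq0.9\ve_0\gamma$ in $D_{2\delta}$. This follows from the Harnack inequality if $\xi^+=\xi^{\tau^+}$, and from $|\xi^0|\leq C(n)\delta$ if $\xi^+\equiv\ve_0/2$. So the disc in (e) for level $i+1$ stays in a compact subset of $\{\xi^0<Y<\xi^+\}$. There $\widetilde v_j\to-\infty$ by Steps 4 and 1. Hence (e) holds too, and we have the desired contradiction.
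\end{proof}

\begin{proposition}\label{normal}
For small $r$, the set $\Sigma\cap B_{r/2}$ has empty interior. It carries a H\"older continuous unit vector field $\nu$ with $|\nu-e|\leq\frac1{100}$, such that for smooth $\varphi$
\begin{equation}\label{maxp}
\varphi|_\Sigma\mbox{ has a local maximum at }y\quad\Longrightarrow\quad\Delta_{\nu(y)^\perp}\varphi(y)\leq0.
\end{equation}
\end{proposition}

\begin{proof}
By (d), $s^-=0$. So for each $y\in\Sigma\cap B_{r/2}$,
\begin{equation}\label{supp}
h(y+se)\geq h(y)+ts+|s|^\beta\quad\mbox{for }|s|\leq2H_0.
\end{equation}
A continuous function on a segment is touched from above by a parabola at some interior point. Since $\beta<2$, the set $\Sigma\cap B_{r/2}$ contains no segment parallel to $e$.

Orient each $\nu_i$ so that $\nu_i\cdot e>0$, and let $\nu(y)=\lim\nu_i$. Then $|\nu(y)-\nu_i|\leq C\theta_i$. The line $y+se$ crosses the graph in (b), so \eqref{supp} gives $h(y)\leq q_i(y)+2E_i$. Put $p_i=q_i+\Lambda_i((x-y)\cdot\nu_i)^2$. On $\Sigma$ we then have
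\begin{equation}\label{pi}
\begin{gathered}
u-p_i\geq-2E_i\ \mbox{ in }\mathcal C_i,\qquad u-p_i\geq9E_i\ \mbox{ on the faces},\\
(u-p_i)(y)\leq2E_i.
\end{gathered}
\end{equation}

Let $\tilde y\in\Sigma\cap B_{r/2}$ satisfy $|y-\tilde y|\leq E_i^2$, and mark its data by a tilde. Consider
$$u-\tfrac12(p_i+\tilde p_i)+100N_i|x-y|^2\quad\mbox{on }\Sigma\cap\mathcal C_i\cap\widetilde{\mathcal C}_i\cap\overline B_{R_i/2}(y).$$
By \eqref{pi}, it is at most $3E_i$ at $y$, and at least $3.5E_i$ on the faces and on the sphere. So it has a local minimum on $\Sigma$. Lemma \ref{sing}(1) gives
$$\Lambda_i(1-\nu_i\cdot\tilde\nu_i)=\Lambda_i\,\mu(\nu_i\otimes\nu_i+\tilde\nu_i\otimes\tilde\nu_i)\leq CN_0.$$
Since $E_i$, $\theta_i$ and $1/\Lambda_i$ are geometric sequences, $\nu$ is H\"older continuous.

Suppose that \eqref{maxp} fails. We may assume that $\varphi(y)=0$ and $\varphi\leq-c|x-y|^2$ on $\Sigma$ near $y$. As $N_i\to0$, \eqref{pi} shows that for large $i$ the minimum of $u-p_i-\varphi$ on $\Sigma\cap\mathcal C_i$ is attained at an interior point $y_i$ of $\mathcal C_i$. Therefore
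$$\mu\big(\nabla^2q_i+2\Lambda_i\nu_i\otimes\nu_i+\nabla^2\varphi(y_i)\big)\leq0.$$
The matrices $\nabla^2q_i$ are bounded and have zero trace on $\nu_i^\perp$, while $\Lambda_i\to\infty$. So the left side tends to $\Delta_{\nu(y)^\perp}\varphi(y)>0$, a contradiction.
\end{proof}

\section{The leaves and the proofs of the theorems}

Fix a small $r$, and dilate so that the ball $B_{r/2}$ of Proposition \ref{normal} becomes $B_4$.

\begin{proposition}\label{leaf}
Each $y\in\Sigma\cap B_{1/10}$ lies on a minimal graph over $D_1$ which is contained in $\Sigma$ and has slope at most $\frac1{50}$. Two such graphs are disjoint or equal, and $u$ is harmonic on each of them.
\end{proposition}

\begin{proof}
\textbf{Step 1}: Segments can be lifted to $\Sigma$.

Applying \eqref{maxp} to $\exp(K\varphi)$ with $K\to\infty$, we see that $\nabla\varphi$ is parallel to $\nu$ at every local maximum of $\varphi|_\Sigma$. Let $\xi=-\nu'/\nu_n$, so that $|\xi|\leq\frac1{50}$. For $a\in\R^{n-1}$, the continuous field $(a,\xi\cdot a)$ is then orthogonal to all proximal normals of $\Sigma$. By the viability theorem \cite[Chapter 4, Section 2]{CLSW}, such a field has an integral curve in $\Sigma$ starting from each point of $\Sigma$. Hence, given $x\in\Sigma$ with $|x_n|\leq1$, any segment in $D_3$ starting at $x'$ has a lift to $\Sigma$ starting at $x$, along which $dx_n=\xi\cdot dx'$. Let $\Sigma^*=\Sigma\cup\{|x_n|\geq1\}$. At the added points we use horizontal lifts.

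\textbf{Step 2}: Gaps do not close.

Let $\bar x\notin\Sigma$, with $|\bar x'|<1$ and $|\bar x_n|\leq\frac12$. We claim that there are $\frac1{50}$-Lipschitz functions $f^-<f^+$ on $D_2(\bar x')$, with graphs in $\Sigma^*$, such that the \emph{gap} $\{f^-<x_n<f^+\}$ contains $\bar x$ and misses $\Sigma^*$.

Near $\bar x'$, let $f^\pm$ be the heights of the first points of $\Sigma^*$ above and below the level $\bar x_n$. Lifting a segment from each of its ends proves the Lipschitz bound. Where $|f^\pm|<1$, the same argument shows that $f^\pm$ is differentiable, with
\begin{equation}\label{grad}
\nabla f^\pm(x')=\xi(x',f^\pm(x')).
\end{equation}
There $\mathcal Mf^+\leq0\leq\mathcal Mf^-$ in the viscosity sense by \eqref{maxp}. By inf- and sup-convolution, these inequalities also hold weakly for the operator in divergence form.

Let $D_\rho(\bar x')$ be the largest disc over which the gap extends, and suppose $\rho<2$. No point of $\Sigma^*$ lies strictly between $f^-$ and $f^+$ over the boundary of this disc, since the lift of an inward segment would enter the gap. If $f^-<f^+$ on the whole boundary, the local construction would therefore extend the gap. So $f^-=f^+$ at a boundary point, and the Lipschitz bounds give $|f^\pm|<0.6$ there. By \eqref{grad}, near this point $f^+-f^-$ is $C^{1,\alpha}$ up to the boundary for some $\alpha>0$. It is a positive weak supersolution of a uniformly elliptic equation in divergence form with H\"older coefficients. Hopf's lemma holds for such equations \cite{FG,SL}, so its gradient does not vanish at the boundary point. This contradicts \eqref{grad} and proves the claim.

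Now suppose that two $\frac1{50}$-Lipschitz graphs over $D_1$ lie in $\Sigma\cap\{|x_n|\leq\frac12\}$ and differ somewhere. Since $\Sigma$ has empty interior, there is a point $\bar x\notin\Sigma$ between them. Its gap separates them over all of $D_1$. So two such graphs are disjoint or equal.

\textbf{Step 3}: The leaf through $y$.

Choose $\bar x_k\to y$ outside $\Sigma$, in the cone $x_n-y_n>|x'-y'|$. The gap of $\bar x_k$ passes above $y$, and its lower boundary satisfies $f_k^-(y')\to y_n$. A subsequence of $f_k^-$ converges on $D_1$ to a viscosity subsolution of $\mathcal M$, whose graph lies in $\Sigma$ and contains $y$. In the same way, the upper boundaries of gaps below $y$ converge to a supersolution. By Step 2 the two limits coincide. They define a Lipschitz viscosity solution of $\mathcal Mf=0$, which is smooth by comparison with the classical solution on each smaller disc. Call its graph $M$.

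\textbf{Step 4}: $u$ is harmonic on $M$.

We know that $u|_M$ is subharmonic. If it is not harmonic, then for some smooth $\varphi$ the function $(u-\varphi)|_M$ has a strict local minimum at a point $y_1$ where $\Delta_M\varphi>0$. Adding a large multiple of $\operatorname{dist}(\cdot,M)^2$ to $\varphi$, we arrange that $\mu(\nabla^2\varphi)>0$ near $y_1$. Let $\Sigma_k$ be the part of $\Sigma$ between the $k$-th lower and upper gaps of Step 3. Over $D_1$ it is open and closed in $\Sigma$, contains $M$, and converges to $M$. So for large $k$, $(u-\varphi)|_\Sigma$ has a local minimum at a point of $\Sigma_k$ near $y_1$. This contradicts Lemma \ref{sing}(1).
\end{proof}

The next lemma bounds from below the mass of $\Delta u$ on one side of a leaf.

\begin{lemma}\label{mass}
Let $M\subset\Omega$ be a minimal graph $x_n=f(x')$ over $D_1$ with slope at most one, and suppose that $u$ is harmonic on $M$. Put $\zeta=x_n-f(x')$. Then for small $s>0$,
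$$A(s):=\int_{\{|x'|<1/2,\ 0<\zeta<s\}}\Delta u\geq c\,s^{1-\frac2m},$$
where $c$ depends only on $n$ and a lower bound for $\psi$.
\end{lemma}

\begin{proof}
Let $\nu$ be the upward unit normal of $M$, extended vertically. For $0\leq\eta\in C_c^\infty(D_{1/2})$ put
$$J(s)=\int_Mu(x+se_n)\,\Delta_M\eta.$$
This function is Lipschitz and $J(0)=0$. For smooth $u$ we would have $J(s)=\int_M\eta\,U(\nu,\nu)(x+se_n)$. By approximation, $J(s)\,ds$ is the image under $\zeta$ of the measure $\eta|\nabla\zeta|U(\nu,\nu)$, so $J\geq0$. Likewise, $|J''|$ is at most the image of $C\Delta u$ restricted to $|x'|<\frac12$.

We claim that $J'(0+)=0$. Since $\nabla u\in BV_{loc}$ and $u$ is Lipschitz, the part of $\nabla^2u$ on $M$ is $\vartheta\,\nu\otimes\nu\,\mathcal H^{n-1}$, where $\vartheta\geq0$ is the jump of $\partial_\nu u$. Let $Z(x')$ be a smooth field tangent to $M$ and supported in $|x'|<\frac12$, and let $\chi\in C_c^\infty(-1,1)$ equal one near $0$. We test the identity $\operatorname{div}U=0$ with $\chi(\zeta/s)Z$. By the Cauchy-Schwarz inequality for $U$, and with $\eta\geq1$ on the support of $Z$, the term containing $\chi'$ is at most
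$$\frac Cs\Big(\int_{-s}^sJ\Big)^{1/2}\Big(\int_{\{|x'|<1/2,\ 0<|\zeta|<s\}}\Delta u\Big)^{1/2}\to0.$$
Thus $\int_M\vartheta\operatorname{div}_MZ=0$, and $\vartheta$ is constant. The Jacobi equation gives $\Delta_M\nu_n\leq0$. Hence for every $\eta$,
$$J'(0+)-J'(0-)=\vartheta\int_M\nu_n\Delta_M\eta\leq0.$$
Since $J'(0+)\geq0\geq J'(0-)$, the claim follows. Consequently $J(s)\leq CsA(s)$.

Proposition \ref{alg}(1) and Young's inequality, applied to smooth approximations, give
$$U(\nu,\nu)+s^2\Delta u\geq c\,s^{2-\frac2m}$$
as measures. We multiply by a fixed $\eta\not\equiv0$ and integrate over $0<\zeta<s$. This gives $Cs^2A(s)\geq cs^{3-2/m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If a point of a minimal hypersurface $M$ is not in $\Sigma$, then $\Delta_Mu\geq\mu(\nabla^2u)>0$ there. So $\Sigma$ contains every minimal hypersurface on which $u$ is harmonic. Conversely, let $B'$ be any small ball centered at a point of $\Sigma$. By Proposition \ref{leaf}, the point $y_r\in B'$ of Lemma \ref{point} belongs to $\Sigma_0$ for small $r$. Hence $\Sigma_0$ is dense in $\Sigma$, and the theorem follows.
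\end{proof}

\begin{proof}[Proof of Theorem \ref{main-1}]
If $\Sigma\neq\emptyset$, Theorem \ref{main} provides a leaf, and Lemma \ref{mass} applies to it after a dilation. We always have $A(s)\to0$ as $s\to0$, which proves (1). If $u\in W^{2,m/2}_{loc}$, H\"older's inequality gives $A(s)=o(s^{1-2/m})$. If $u\in C^{1,\alpha}_{loc}$, then $\Delta u$ has mass at most $Cs^{n-1+\alpha}$ in balls of radius $s$, so $A(s)\leq Cs^\alpha$. This proves (2).

For (3), take the graphs which cover a small neighborhood of a point of $\Sigma_0$, together with their limits. Let $T$ be the compact set of their heights at $x'=0$. By the Harnack inequality, the vertical distance between two of them over $D_{1/2}$ is comparable to its value at $0$. So their union over $D_{1/2}$ is a Lipschitz image of $D_{1/2}\times T$.

Put $a=1-\frac2m$. Since $\Delta u$ is locally finite, Lemma \ref{mass} shows that an $s$-separated subset of $T$ has at most $Cs^{-a}$ points. Hence $|T|=0$. It also shows that the lengths $d_k$ of the bounded complementary intervals of $T$ satisfy $\sum d_k^a<\infty$. Remove the first $k_0$ of these intervals from the convex hull of $T$. The remaining intervals $I$ cover $T$, and $\sum|I|^a\leq\sum_{k>k_0}d_k^a$ because $|T|=0$. Thus $\mathcal H^a(T)=0$, and so $\mathcal H^{n-1+a}(D_{1/2}\times T)=0$.
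\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
Let $\alpha=2-\frac2m\in(1,2)$. Fix a unit vector $\nu$ and $0<d<1$, and let $\omega$ be the sine of the angle between $P$ and $\nu^\perp$. Since $(\alpha-2)(m-1)+\alpha=0$, Proposition \ref{alg}(1) shows that
\begin{equation}\label{sub}
\tr_PA\geq c\,(d^{\alpha-2}\omega^2+d^\alpha)\ \mbox{ for all }P\quad\Longrightarrow\quad Q(A)\geq c'>0.
\end{equation}

(1) Take the given point as the origin. After a dilation, the second fundamental form of $M$ is at most $\ve$ in $B_1$. Let $d$ be the distance to $M$, $\nu=\nabla d$ and $\underline u=(1+|x|^2)d^\alpha$. Off $M$, minimality gives $|\Delta_Pd|\leq C\ve(d+\omega^2)$. So in $B_\rho\setminus M$,
$$\Delta_P\underline u\geq\alpha(\alpha-1)d^{\alpha-2}\omega^2+2d^\alpha-C\rho\,d^{\alpha-1}\omega-C\ve\,d^{\alpha-1}(d+\omega^2).$$
For small $\rho$ and $\ve$, \eqref{sub} applies. No smooth function touches $\underline u$ from above on $M$. Hence $K\underline u$ is a viscosity subsolution for large $K$. Let $u$ be the solution in $B_\rho$ with the same boundary values, obtained as a uniform limit of smooth solutions. Then $u\geq K\underline u\geq0$, while $u|_M$ is subharmonic with zero boundary values. So $u=0$ on $M\cap B_\rho$, and $M\cap B_\rho\subset\Sigma$.

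(2) Let $T\subset[-\frac12,\frac12]$ be a self-similar Cantor set of dimension slightly less than $1-\frac2m$. Let $d(s)$ be a regularized distance to $T$: it is comparable to the distance, smooth off $T$, and $|d'|+d|d''|\leq C$. Then $d^{\alpha-2}$ is integrable. Let $g''=d^{\alpha-2}$ and
$$\underline u=Kg(x_n)+|x'|^2d(x_n)^\alpha\in W^{2,1}(B_1).$$
With $\nu=e_n$ we have, almost everywhere,
$$\Delta_P\underline u\geq(K-C)d^{\alpha-2}\omega^2-Cd^{\alpha-1}\omega+2d^\alpha.$$
For large $K$, \eqref{sub} and concavity show that a multiple of $\underline u$ is a subsolution. It is constant on each hyperplane $x_n=s$ with $s\in T$. As in (1), the solution $u$ with the same boundary values agrees with it on these hyperplanes. So $\Sigma$ contains $\Sigma'=\{x\in B_1:x_n\in T\}$.

Lemma \ref{sing}(1) holds trivially with $\Sigma'$ in place of $\Sigma$. Hence the point $y_r$ of Lemma \ref{point} can be chosen in $\Sigma'$. Therefore $\Sigma_0$ contains a nonempty relatively open subset of $\Sigma'$, and such a subset has dimension $n-1+\dim T$.
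\end{proof}

It remains to check the example \eqref{Pog}. For it, $U=|x_n|^{-2/m}W$, where the entries of $W$ are polynomials. The entries $W_{\alpha n}$, $\alpha<n$, are divisible by $x_n$, and $W_{nn}=2(n-1)x_n^2$. Hence
$$\frac{\sigma_n}{\sigma_l}(\lambda[U])=\frac{\det W}{x_n^2\,\sigma_l(\lambda[W])}$$
is analytic and positive near the origin, and $U>0$ there for $x_n\neq0$. On $x_n=0$, no smooth function touches $u$ from above, and any $\varphi$ touching from below has $\Delta'\varphi\leq0$. So \eqref{Pog} is a singular viscosity solution. It belongs to $C^{1,1-2/m}$, and to $W^{2,p}$ for every $p<m/2$.

\end{document}
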